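\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Rea}{Re}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ip}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{A linear hyperbolic group that is never discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

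\begin{abstract}
Tholozan and Tsouvalas asked whether there is a linear word-hyperbolic group with no discrete faithful representation in any real linear group. We construct one. It is a subgroup of the compact group $\Sp(16)$, and it is not isomorphic to a discrete subgroup of any connected Lie group. The construction uses superrigidity to force one element, in every representation, to normalize two compact groups which together generate a noncompact one.
\end{abstract}

\maketitle

\section{Introduction}

If a word-hyperbolic group can be written as a group of real matrices, can it be written as a \emph{discrete} group of real matrices? We are allowed to change the representation, and to make the matrices as large as we like. Tholozan and Tsouvalas posed this question in \cite[\S 1.4]{TT}.

Here is one way for discreteness to fail. Consider the rotation
\[
R=\begin{bmatrix} 3/5 & -4/5\\ 4/5 & 3/5\end{bmatrix},
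\]
which has infinite order. Its powers are bounded, and so are the conjugates of any matrix by those powers. More generally, suppose a matrix $a$, whose powers need not be bounded, normalizes two compact groups $K$ and $K'$; it might act on each of them the way $R$ acts on $\mathrm{U}(2)$. If $x$ is a product of finitely many elements of $K$ and $K'$, then the conjugates $a^nxa^{-n}$ stay in a compact set. When these conjugates are distinct, no discrete group contains both $a$ and $x$. The point of having two compact groups is that they may generate a noncompact group, so $x$ can be an element of infinite order in a lattice. Our task is to write down a hyperbolic group all of whose representations contain this picture, and one of whose representations is faithful.

Most familiar hyperbolic groups are discrete linear groups. Convex cocompact groups, and more generally Anosov groups, are so by construction. By work of Agol \cite{Agol} and Haglund--Wise \cite{HW}, every cubulated hyperbolic group even embeds in some $\GL_d(\Z)$.

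In the other direction, M.~Kapovich \cite{MKap} used the superrigidity of lattices in $\Sp(n,1)$ to produce hyperbolic groups that are not linear at all. Canary, Stover and Tsouvalas \cite{CST} found further examples among amalgams of these lattices.

Between these extremes, the known obstructions to discreteness concern targets built from groups of rank one. Tholozan and Tsouvalas \cite{TT} showed that the double of a torsion-free uniform lattice in $\Sp(n,1)$, $n\geq 4$, along a maximal cyclic subgroup is linear, but has no discrete faithful representation in a semisimple group of rank one. Douba and Tsouvalas \cite{DT} gave Anosov groups which do not embed discretely in any finite product of rank one groups.

We answer the question by ruling out all targets at once.

\begin{thm}\label{th:main}
There is a torsion-free word-hyperbolic group $\Gamma$, containing a free product $D*\ip{a}$ of a uniform lattice $D$ in $\Sp(1,1)$ with an infinite cyclic group, such that:
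\begin{itemize}
\item $\Gamma$ is isomorphic to a subgroup of the compact group $\Sp(16)$;
\item for every $d$ and every homomorphism $\rho:\Gamma\to\GL_d(\C)$, there is a finite-index subgroup $D'\subset D$ such that $\{\rho(a^nxa^{-n}):n\in\Z\}$ is relatively compact in $\GL_d(\C)$ for each $x\in D'$.
\end{itemize}
In particular, $\Gamma$ is linear over $\R$, but has no discrete faithful representation in $\GL_d(\R)$ or $\GL_d(\C)$ for any $d$.
\end{thm}

It follows that $\Gamma$ is not linear over $\Z$ and has no Anosov representation. Passing to nonlinear Lie groups does not help.

\begin{cor}
The group $\Gamma$ is not isomorphic to a discrete subgroup of any connected Lie group.
\end{cor}

\begin{proof}
Let $L$ be a connected Lie group with center $Z$, let $\rho:\Gamma\to L$ be a homomorphism, and apply Theorem~\ref{th:main} to $\Ad\circ\rho$. Since $D'$ contains a nonabelian free group, there are commutators $x,y$ in $D'$ with $[x,y]\neq1$. The commutator subgroup of a connected Lie subgroup of $\GL_d(\R)$ is closed in $\GL_d(\R)$ \cite[Ch.~XVIII]{Hoch}. So the elements $\Ad\rho(a^nxa^{-n})$ and $\Ad\rho(a^nya^{-n})$ lie in a compact subset of $[\Ad L,\Ad L]$, and hence of $L/Z$. The commutator map of $L$ factors continuously through $L/Z\times L/Z$. Thus $\rho$ sends the infinitely many elements $a^n[x,y]a^{-n}$ into a compact set.
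\end{proof}

\begin{rem}
The group $\Gamma$ is a tree of groups, with vertex groups $D*\ip a$, twelve lattices in $\Sp(2,1)$ and two lattices in $\Sp(4,1)$, together with relations identifying four further pairs of subgroups. Its faithful representation depends on transcendental parameters, and the proof gives no control over their algebraic specializations.
\end{rem}

\begin{question}
Is $\Gamma$ linear over a number field? Does every hyperbolic subgroup of $\GL_d(\Q)$ have a discrete faithful real representation?
\end{question}

\subsection{Outline of the proof}
By superrigidity, a representation of a lattice in $\Sp(n,1)$ comes with a representation of the ambient algebraic group. In particular it comes with many compact groups, which contain no nontrivial element of the lattice. When two lattices are amalgamated along an arithmetic subgroup, some of these compact groups become identified. We choose compact groups $M$ and $M'$ which generate the ambient group of $D$. Chains of amalgams carry $M$, $aMa^{-1}$ and $a^2Ma^{-2}$ to a single lattice, where any two of them visibly generate the same compact group $K$. So $a$ normalizes $K$. We do the same for $M'$. This argument is short, and is given in section~\ref{s:proof}.

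Most of the work goes into showing that the resulting group is linear. In section~\ref{s:lattices} we construct the lattices. In section~\ref{s:core} we find a faithful representation of $D*\ip a$ in which $a$ does normalize two such compact groups. In section~\ref{s:generic} we show that gluing representations with generic inner products realizes amalgamated products, and we determine which elements of the result are supported on certain subspaces. In section~\ref{s:group} we assemble $\Gamma$ and check that it is hyperbolic.

The use of superrigid lattices as vertex groups comes from \cite{CST,TT}. Proving linearity of an amalgam by following the leading term in a transcendental parameter goes back to Nisnewitsch \cite{Nis} and Shalen \cite{Sha}, and linearity of doubles is proved in the same spirit in \cite{TT}. A rational rotation of infinite order is also what drives the examples of Leary and Minasyan \cite{LM}.

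\subsection{Supports}
Let $V$ be a finite-dimensional real vector space with a symmetric bilinear form. We extend the form to a Hermitian form on the right module $V\otimes\HH$ over the quaternions, and write $\Sp(V)$ for its isometry group. When discussing elements of $\Sp(V)$, we use the same letter for a subspace $E\subset V$ and for $E\otimes\HH$.

We say $g$ is \emph{supported on} $E$ if $(g-1)V\subset E$. The elements supported on $E$ form a group. If $E$ is nondegenerate, with orthogonal projection $\pi_E$, we regard $\Sp(E)$ as a subgroup of $\Sp(V)$ by
\begin{equation}\label{eq:extend}
g\longmapsto 1+(g-1)\pi_E .
\end{equation}
Suppose $V$ is Euclidean. Then $\Sp(E)$ is exactly the group of elements supported on $E$. Also $2\Rea\ip{x,(1-g)x}=|x-gx|^2$, so
\begin{equation}\label{eq:definite}
\ip{x,(g-1)x}=0\quad\text{if and only if}\quad gx=x.
\end{equation}

Put $F=\Q(\sqrt2)\subset\R$ and $\HH_F=F+Fi+Fj+Fk$. When $V$ is defined over $F$, an element of $\Sp(V)$ is \emph{rational} if it preserves $V\otimes_F\HH_F$.

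\begin{lem}\label{le:witt}
Let $E,S$ be subspaces of a Euclidean space $V$, and let $g\in\Sp(V)$ satisfy $(g-1)E^\perp\subset S$. Then $g=hh'$ with $h\in\Sp(S)$ and $h'\in\Sp(E)$. If $V,E,S$ are defined over $F$ and $g$ is rational, then $h$ and $h'$ can be taken rational.
\end{lem}

\begin{proof}
For $y\in E^\perp$, the vectors $y$ and $gy$ have the same component in $S^\perp$. So $\pi_Sy\mapsto\pi_Sgy$ is a well-defined isometry between quaternionic subspaces of $S$. By Witt's theorem over $\HH$ or $\HH_F$, it extends to some $h\in\Sp(S)$. Then $h^{-1}g$ fixes $E^\perp$ pointwise.
\end{proof}

\section{Three arithmetic lattices}\label{s:lattices}

Let $\sigma$ be the nontrivial automorphism of $F$, let $\OO=\Z[\sqrt2]$, and put $\beta=\sqrt2-1$. For a quadratic space $V$ over $F$ we write $V$ and $V^\sigma$ for its two real completions, and set
\[
G_V=\Sp(V)\times\Sp(V^\sigma).
\]
This is the group of real points of a simply connected $\Q$-simple group, whose $\Q$-points are the rational elements of $\Sp(V)$. Put $e_n=R^n(1,0)\in\Q^2$. These unit vectors are pairwise nonparallel, and $e_n\cdot e_{n+1}=3/5$.

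We use three quadratic spaces over $F$.
\begin{itemize}
\item The \emph{plane} $U$ has a basis of unit vectors $u,v$ with $\ip{u,v}=\beta$.
\item The \emph{leg} $Y$ has a basis of unit vectors $u,v,s$ with $\ip{u,v}=\ip{u,s}=\beta$ and $\ip{v,s}=\beta^2+\epsilon$. Here $\epsilon=\beta^k$ for an integer $k\geq2$, which will be taken large in section~\ref{s:group}. The \emph{marked planes} of $Y$ are $U$, with ordered basis $(u,v)$, and $S$, with ordered basis $(u,s)$.
\item The \emph{hub} $X$ is the orthogonal sum of $P=F^2$ and a space with basis $g_0,g_1,g_2$, where $\ip{g_i,g_i}=1-\beta^2$ and $\ip{g_i,g_j}=-\beta(1-\beta^2)$ for $i\neq j$. Its marked planes are $U_0,U_1,U_2$, where $U_j$ has ordered basis $(e_j,\beta e_j+g_j)$.
\end{itemize}
The ordered bases identify every marked plane isometrically with $U$. All three spaces are positive definite, while $U^\sigma,Y^\sigma,X^\sigma$ have signatures $(1,1),(2,1),(4,1)$. For $Y$, this is because the Gram matrix of the basis $v-\beta u$, $s-\beta u$ of $u^\perp$ has eigenvalues $1-\beta^2\pm\epsilon$. For $X$, it is because the Gram matrix of the $g_j$ has eigenvalues $(1-\beta^2)(1-2\beta)$ and, twice, $(1-\beta^2)(1+\beta)$.

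We need lattices which agree on marked planes. Identify $V\otimes_FV\otimes_F\HH_F$ with the endomorphisms of $V\otimes_F\HH_F$ by letting $x\otimes y\otimes q$ act as $w\mapsto xq\ip{y,w}$. This identification is compatible with \eqref{eq:extend}. We will choose a full $\OO$-lattice $L(V)\subset V\otimes_FV$, stable under exchanging the factors, and put
\[
\Lambda(V)=\{g\in\Sp(V):\ g-1\in N\cdot L(V)\otimes_\OO\OO[i,j,k]\}.
\]
For a sufficiently divisible integer $N$ this is a group. It contains a principal congruence subgroup and is contained in one of level $3$, so it is torsion-free and arithmetic. Since $V$ is anisotropic, $\Lambda(V)$ is a uniform lattice in $G_V$, and also in $\Sp(V^\sigma)$. In particular it is hyperbolic.

For $U$ and $Y$, let $L(V)$ be spanned by the tensor products of the basis vectors. Each marked plane $E$ inherits a lattice $L(E)$ from $U$. For the hub, note that if $i\neq j$ then the sum
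\[
(U_0\otimes U_0)+(U_1\otimes U_1)+(U_2\otimes U_2)+(U_i\otimes U_j)
\]
is direct. Indeed, $U_i\cap U_j=0$; and if $l$ is the third index, then $U_l\cap(U_i+U_j)$ is spanned by $e_l$, and $e_l\otimes e_l$ has a nonzero component in $U_j\otimes U_i$. Choose a linear projection $p_{ij}:X\otimes X\to U_i\otimes U_i$ which kills the other three summands. Let $L'\subset X\otimes X$ be a full lattice, stable under exchanging the factors, and so small that $p_{ij}(L')\subset L(U_i)$ for all $i\neq j$. Put $L(X)=L'+\sum_jL(U_j)$. Then
\begin{equation}\label{eq:split}
p_{ij}(L(X))=L(U_i).
\end{equation}

We use the same $N$ for all three spaces. For each marked plane $E$ of $V=X$ or $Y$, we then have $\Lambda(V)\cap\Sp(E)=\Lambda(E)$, a copy of
\[
D:=\Lambda(U).
\]
This subgroup acts cocompactly on a totally geodesic subspace of the quaternionic hyperbolic space of $V^\sigma$, so it is quasiconvex in $\Lambda(V)$.

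\begin{lem}\label{le:deep}
Let $E,E'$ be marked planes of $V=X$ or $Y$, possibly equal, and let $\Omega\subset G_V$ be compact. If $N$ is large enough, every $\gamma\in\Lambda(V)\cap G_E\,\Omega\,G_{E'}$ is a product $hh'$ of rational elements $h\in\Sp(E)$ and $h'\in\Sp(E')$.
\end{lem}

\begin{proof}
Let $x$ and $y$ range over fixed $F$-bases of $E^\perp$ and $E'^\perp$. The functions $g\mapsto\ip{x,(g-1)y}$ from $G_V$ to $\HH\times\HH$ are left $G_E$-invariant and right $G_{E'}$-invariant, so they are bounded on $G_E\,\Omega\,G_{E'}$. On $\Lambda(V)$ they take values in $N$ times a fixed lattice. For large $N$ they therefore vanish at $\gamma$. This says that $(\gamma-1)E'^\perp\subset E$, and Lemma~\ref{le:witt} applies.
\end{proof}

\begin{prop}\label{pr:malnormal}
Let $E,E'$ be marked planes of $V=X$ or $Y$. If $N$ is large enough, and $\gamma\in\Lambda(V)$ satisfies $\Lambda(E)\cap\gamma\Lambda(E')\gamma^{-1}\neq1$, then $E=E'$ and $\gamma\in\Lambda(E)$.
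\end{prop}

\begin{proof}
Fix vectors $t\in E^\sigma$ and $t'\in E'^\sigma$ of norm $-1$, and let $\Omega\subset G_V$ be the compact set of elements whose second component takes $t'$ to $t$. A nontrivial element $\delta$ of the intersection fixes the orthogonal complement of the $\HH_F$-subspace $Z=E\cap\gamma E'$. If $Z^\sigma$ were positive definite, $\delta$ would lie in a compact subgroup of $G_V$, and so have finite order. Hence $Z^\sigma$ contains a vector $x$ of norm $-1$. By Witt's theorem, $x\in\Sp(E^\sigma)t$ and $\gamma^{-1}x\in\Sp(E'^\sigma)t'$. So $\gamma\in G_E\,\Omega\,G_{E'}$.

Lemma~\ref{le:deep} gives $\gamma=hh'$, and then $Z=h(E\cap E')$. Two distinct marked planes meet in $0$ or in the line spanned by a unit vector, and in neither case does $Z^\sigma$ have a negative vector. So $E=E'$ and $\gamma\in\Sp(E)$.
\end{proof}

The other property we need is shared by the hub and by the group of the next section, so we give it a name.

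\begin{defn}\label{de:clean}
A \emph{center} consists of a Euclidean space $V_0$, a countable group $A_0\subset\Sp(V_0)$, and finitely many planes $U_i\subset V_0$, any two of which meet in $0$. Each $U_i$ is identified isometrically with $U$, and we require that $A_0\cap\Sp(U_i)$ be the resulting copy $D_i$ of $D$.

A plane $P\subset V_0$ is \emph{clean} if it meets each $U_i$ in a line, and if for all $i,j$, all $c\in A_0$ and all rational $g\in\Sp(U_i)$,
\[
(gc-1)U_j^\perp\subset P\quad\Longrightarrow\quad c\in D_iD_j .
\]
\end{defn}

\begin{prop}\label{pr:hub}
If $N$ is large enough, the plane $P$ is clean for the center formed by $X$, $\Lambda(X)$ and $U_0,U_1,U_2$.
\end{prop}

\begin{proof}
Suppose $(gc-1)U_j^\perp\subset P$. The rational case of Lemma~\ref{le:witt} gives $c\in G_{U_i}G_PG_{U_j}$. The group $G_P=\Sp(2)\times\Sp(2)$ is compact, so Lemma~\ref{le:deep} gives $c=hh'$ with rational $h\in\Sp(U_i)$ and $h'\in\Sp(U_j)$. If $i=j$, then $c\in D_i$. Otherwise write
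\[
c-1=(h-1)+(h'-1)+(h-1)(h'-1).
\]
The three terms lie in $U_i\otimes U_i$, $U_j\otimes U_j$ and $U_i\otimes U_j$, each tensored with $\HH_F$. Applying $p_{ij}$ and using \eqref{eq:split}, we get $h\in D_i$. Then $h'=h^{-1}c\in D_j$.
\end{proof}

From now on $N$ is large enough for Propositions~\ref{pr:malnormal} and~\ref{pr:hub}. It is chosen after $\epsilon$.

\section{A free product in $\Sp(4)$}\label{s:core}

Let $J$ be the rotation of $\R^2$ by a right angle, and fix a transcendental real number $z$ with $\beta^2+z^2<1$. Let $V_0=P\oplus P'$ be the sum of two copies of the Euclidean plane $\R^2$, with inner products between the summands given by
\[
\ip{(x,0),(0,y)}=x\cdot(\beta+zJ)y .
\]
This form is positive definite, and $a=(R,R)$ preserves it. Put $u_n=(e_n,0)$ and $v_n=(0,e_n)$, and let $U_n$ be their span. Then $\ip{u_n,v_n}=\beta$, so $U_n$ is a copy of $U$. Distinct $U_n$ meet in $0$. Let $D_n\subset\Sp(U_n)$ be the copy of $D$, so that $D_n=a^nD_0a^{-n}$, and let $C$ be the group generated by $D_0$ and $a$. Note that $a$ normalizes $\Sp(P)$ and $\Sp(P')$.

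\begin{prop}\label{pr:core}
We have $C=D_0*\ip a$. The data $V_0$, $C$ and $U_0,\dots,U_5$ form a center, for which both $P$ and $P'$ are clean.
\end{prop}

\begin{proof}
The matrix entries of elements of $C$ are polynomials in $z$ over $\HH_F$, so we may treat $z$ as an indeterminate.

If $1\neq d\in D$, then $d-1$ is invertible on $U$. Otherwise $d$ would fix a nonzero rational vector. The stabilizer of such a vector in $G_U$ is the compact group $\Sp(1)\times\Sp(1)$, so $d$ would have finite order.

The projection $\pi_{U_n}$ has degree one in $z$. For $m\neq n$, the coefficients of $z$ in $\ip{u_n,v_m}$ and $\ip{v_n,u_m}$ are nonzero, while $\ip{u_n,u_m}$ and $\ip{v_n,v_m}$ are constant. So the coefficient of $z$ in $\pi_{U_n}$ maps $U_m$ isomorphically to $U_n$. By \eqref{eq:extend} we obtain the following.
\begin{itemize}
\item[$(*)$] If a polynomial vector $x$ has leading coefficient in $U_m$, and $1\neq d\in D_n$ with $n\neq m$, then $\deg(dx)=\deg x+1$, and $dx$ has leading coefficient in $U_n$.
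\end{itemize}

Every element of $D_0*\ip a$ can be written as
\begin{equation}\label{eq:coreword}
c=d_1\cdots d_r\,a^k,\qquad 1\neq d_t\in D_{n_t},\quad n_t\neq n_{t+1}.
\end{equation}
If $r\geq1$ and $m+k\neq n_r$, then $cu_m$ has degree $r$ by $(*)$, so $c$ acts nontrivially. Since $a$ has infinite order, $C=D_0*\ip a$.

Now suppose $(gc-1)U_j^\perp\subset P$ with $g\in\Sp(U_i)$. By Lemma~\ref{le:witt}, $gc\in\Sp(P)\Sp(U_j)$. The vector
\[
x_j=(ze_j-\beta Je_j,\ Je_j)
\]
is orthogonal to $P$ and to $U_j$, so $gc$ fixes it. Hence
\begin{equation}\label{eq:xj}
cx_j-x_j\in U_i .
\end{equation}
Condition \eqref{eq:xj} depends only on the double coset $D_icD_j$. Replace $c$ by an element of this double coset for which $r$ in \eqref{eq:coreword} is minimal.

If $r\geq1$, minimality gives $n_1\neq i$ and $n_r\neq j+k$. The vector $a^kx_j=x_{j+k}$ has degree one and leading coefficient $u_{j+k}$. By $(*)$, $cx_j$ has degree at least two and leading coefficient in $U_{n_1}$. This contradicts \eqref{eq:xj}. So $c=a^k$, and the first component of $cx_j-x_j$ is $zw-\beta Jw$, where $w=e_{j+k}-e_j$. By \eqref{eq:xj}, both $w$ and $Jw$ are multiples of $e_i$. Thus $w=0$, $k=0$ and $c=1$.

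This proves the implication in Definition~\ref{de:clean} for $P$. The case $g=1$, $i=j$ shows that $C\cap\Sp(U_i)=D_i$. The argument for $P'$ is obtained by exchanging the two summands and replacing $z$ by $-z$.
\end{proof}

\section{Generic amalgams}\label{s:generic}

A \emph{star} consists of Euclidean spaces $V_0,V_1,\dots,V_r$ and, for each $i\geq1$, an isometric identification of a subspace $E_i\subset V_0$ with a subspace of $V_i$. Write $T_i$ for the orthogonal complement of $E_i$ in $V_i$. In this section $E_i^\perp$ always denotes its orthogonal complement in $V_0$. The vector space
\[
V=V_0\oplus T_1\oplus\dots\oplus T_r
\]
contains each $V_i$. Let $\QQ$ be the affine space of symmetric bilinear forms on $V$ which restrict to the given form on every $V_i$. The positive definite forms make up a nonempty open subset of $\QQ$. For each $q\in\QQ$, every $\Sp(V_i)$ acts on $V$ by \eqref{eq:extend}, with matrices depending polynomially on $q$. The actions of $\Sp(V_0)$ and $\Sp(V_i)$ agree on $\Sp(E_i)$.

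A \emph{reduced word} of length $m$ is an expression
\begin{equation}\label{eq:word}
w=c_0\gamma_1c_1\cdots\gamma_mc_m,\qquad c_t\in\Sp(V_0),\quad\gamma_t\in\Sp(V_{i_t})\setminus\Sp(E_{i_t}),\quad i_t\geq 1,
\end{equation}
in which $c_t\notin\Sp(E_{i_t})$ whenever $i_t=i_{t+1}$. The next lemma says that the support of a reduced word controls its first letter.

\begin{lem}\label{le:leading}
Let $w$ be a reduced word of length $m\geq1$, and put $i=i_1$. Suppose $w$ is supported on a subspace $\Sigma\subset V$ for every $q\in\QQ$. Then:
\begin{enumerate}
\item $(c_0-1)E_i^\perp\subset\Sigma$;
\item if $c_0=1$, then $(\gamma_1-1)T_i\subset\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Enlarge the star by a line $V_*=T_*$, with $E_*=0$. The word $w$ is still supported on $\Sigma$ for every positive definite form on the enlarged space, and therefore, by Zariski density, for every form.

For each index $k\neq0$, including $*$, choose real vectors $\xi_k\in T_k$ and $\zeta_k\in E_k^\perp$ with $|\zeta_k|\leq1$. We require that $\xi_*\neq0$, that $\gamma_t\xi_{i_t}\neq\xi_{i_t}$ for all $t$, and that $c_t\zeta_{i_t}\neq\zeta_{i_t}$ whenever $i_t=i_{t+1}$. As $w$ is reduced, this excludes only finitely many proper subspaces. For $\lambda\in\R$, define a form $q_\lambda$ by
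\[
q_\lambda(y,x)=\lambda\ip{y,\xi_k}\ip{\zeta_k,x},\qquad
q_\lambda(y,y')=3\lambda^2\ip{y,\xi_k}\ip{\xi_l,y'}
\]
for $x\in V_0$, $y\in T_k$, $y'\in T_l$ and $k\neq l$.

Say that a polynomial vector $x(\lambda)$ has \emph{type} $k$ if its leading coefficient $y$ lies in $V_k$ and $\mu:=\ip{\xi_k,y}\neq0$. Suppose $x$ has type $k$ and degree $d$, and let $c\in\Sp(V_0)$. Then $\pi_{V_0}x=\lambda^{d+1}\zeta_k\mu+O(\lambda^d)$, so
\begin{equation}\label{eq:step1}
cx=x+\lambda^{d+1}(c-1)\zeta_k\mu+O(\lambda^d),\qquad cx-x\in V_0.
\end{equation}
Let $l\neq0$. The components of $x$ in the spaces $T_{k'}$ with $k'\neq k$ have degree less than $d$. Hence
\[
\pi_{V_l}(cx)=\lambda^{d+2}\xi_l\kappa\mu+O(\lambda^{d+1}),\qquad
\kappa=\begin{cases}\ip{\zeta_l,(c-1)\zeta_k}+3&\text{if }l\neq k,\\ \ip{\zeta_k,(c-1)\zeta_k}&\text{if }l=k.\end{cases}
\]
If $l\neq k$, then $|\kappa|\geq1$. If $l=k$ and $c\zeta_k\neq\zeta_k$, then $\kappa\neq0$ by \eqref{eq:definite}. In either case, let $\gamma\in\Sp(V_l)$ satisfy $\gamma\xi_l\neq\xi_l$. Then $\gamma cx$ has degree $d+2$ and leading coefficient $(\gamma-1)\xi_l\kappa\mu$, and it has type $l$ by \eqref{eq:definite}.

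Start from the constant vector $\xi_*$, which has type $*$, and apply this $m$ times. We find that $\gamma_1c_1\cdots\gamma_mc_m\xi_*$ has type $i$ and degree $2m$, with leading coefficient a nonzero multiple of $(\gamma_1-1)\xi_i$. By \eqref{eq:step1}, the coefficient of $\lambda^{2m+1}$ in $w\xi_*$ is $(c_0-1)\zeta_i$ times a nonzero quaternion. But all coefficients of $(w-1)\xi_*$ lie in $\Sigma$. So $(c_0-1)\zeta_i\in\Sigma$, and if $c_0=1$ then $(\gamma_1-1)\xi_i\in\Sigma$. The allowed $\zeta_i$ span $E_i^\perp$, and the allowed $\xi_i$ span $T_i$.
\end{proof}

Now suppose we are given countable groups $A_i\subset\Sp(V_i)$, for $0\leq i\leq r$, such that
\begin{equation}\label{eq:exact}
A_0\cap\Sp(E_i)=A_i\cap\Sp(E_i)\qquad(1\leq i\leq r).
\end{equation}
Let $A$ be the group obtained by amalgamating each $A_i$ to $A_0$ along this common subgroup. It acts on $V$ for every $q\in\QQ$. By \eqref{eq:exact}, every element of $A$ is given by a reduced word with letters in the $A_i$.

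For $w\in A$ and a subspace $\Sigma$, the condition that $w$ be supported on $\Sigma$ is Zariski closed in $\QQ$. We call $q$ \emph{generic} if it satisfies only those of these conditions which hold on all of $\QQ$, where $\Sigma$ ranges over $0$ and the finitely many other subspaces under discussion. Almost every $q$ is generic.

\begin{prop}\label{pr:faithful}
For generic $q$, the action of $A$ on $V$ is faithful.
\end{prop}

\begin{proof}
The group $A_0$ acts faithfully. Suppose a reduced word of positive length acts trivially. Then it is supported on $0$ for every $q$. By Lemma~\ref{le:leading}(1), $c_0\in\Sp(E_{i_1})$, so we may absorb $c_0$ into $\gamma_1$. Then part (2) gives $\gamma_1\in\Sp(E_{i_1})$, a contradiction.
\end{proof}

We will amalgamate twice, so we need to verify \eqref{eq:exact} for groups which are themselves amalgams. Given a center $(V_0,A_0,\{U_i\})$, we \emph{attach legs} to it as follows. Take $E_i=U_i$, let $V_i$ be a copy $Y_i$ of $Y$ glued along its marked plane $U$, and let $A_i=\Lambda(Y_i)$. Write $S_i$ for the other marked plane of $Y_i$. Thus $S_i\cap V_0$ is the line spanned by the first basis vector of $U_i$.

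\begin{prop}\label{pr:support}
Attach legs to a center, and let $P$ be a clean plane. Let $I$ be a set of at least two indices $i$ for which the first basis vector of $U_i$ lies in $P$. Put $\Sigma=\sum_{i\in I}S_i$, and let $W\subset A$ be generated by the groups $\Lambda(S_i)$ with $i\in I$. Then, for generic positive definite $q$,
\[
A\cap\Sp(\Sigma)=W.
\]
\end{prop}

\begin{proof}
Put $\ell_i=P\cap U_i$. Any two of these lines span $P$. So $\Sigma\cap V_0=P$, while $\Sigma\cap Y_i$ is $S_i$ if $i\in I$ and $\ell_i$ if not. Clearly $W\subset\Sp(\Sigma)$. Conversely, let $w\in A$ be supported on $\Sigma$ for our $q$, and so for all $q$. Write it as in \eqref{eq:word}. We show by induction on $m$ that $w\in W$.

If $m=0$, then $w\in A_0\cap\Sp(P)$. Cleanness, with $g=1$ and $i=j$, puts $w$ in every $D_i$. So $w=1$.

Let $m\geq1$ and $i=i_1$. By Lemma~\ref{le:leading}(1), $(c_0-1)U_i^\perp\subset P$. So $c_0\in D_i$ by cleanness, and we absorb it into $\gamma_1$. By part (2), $(\gamma_1-1)T_i\subset\Sigma\cap Y_i$. If $i\notin I$, this subspace is orthogonal to $T_i$, and \eqref{eq:definite} gives $\gamma_1\in\Sp(U_i)$, which is not so. Hence $i\in I$. By Lemma~\ref{le:witt}, applied in $Y_i$, we have $\gamma_1=hg$ with rational $h\in\Sp(S_i)$ and $g\in\Sp(U_i)$. Then
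\[
h^{-1}w=(gc_1)\gamma_2c_2\cdots\gamma_mc_m
\]
is a reduced word which is supported on $\Sigma$ for all $q$.

If $m=1$, then $gc_1\in\Sp(P)$, and cleanness with $j=i$ gives $c_1\in D_i$. So $w\in\Lambda(Y_i)\cap\Sp(\Sigma)=\Lambda(S_i)$.

If $m\geq2$, put $j=i_2$. Lemma~\ref{le:leading}(1) gives $(gc_1-1)U_j^\perp\subset P$, so $c_1=dd'$ with $d\in D_i$ and $d'\in D_j$. Since $w$ is reduced, $i\neq j$. By Lemma~\ref{le:witt}, $gd=gc_1d'^{-1}$ lies in $\Sp(P)\Sp(U_j)$. It also lies in $\Sp(U_i)$, so it is supported on
\[
U_i\cap(P+U_j)=U_i\cap(\ell_i+U_j)=\ell_i\subset S_i .
\]
Therefore $\gamma_1d=h(gd)$ lies in $\Lambda(Y_i)\cap\Sp(S_i)=\Lambda(S_i)$. The element $(\gamma_1d)^{-1}w=d'\gamma_2\cdots c_m$ is supported on $\Sigma$ and has length $m-1$, so it lies in $W$ by induction.
\end{proof}

\section{The group $\Gamma$}\label{s:group}

Let $A$ be obtained by attaching six legs to the center of Proposition~\ref{pr:core}. We use the ordered basis $(u_n,v_n)$ of $U_n$ for $n=0,1,2$, and the ordered basis $(v_n,u_n)$ for $n=3,4,5$. Exchanging $u$ and $v$ preserves $L(U)$, so this does not change $D_n$. Let $W\subset A$ be generated by $\Lambda(S_0),\Lambda(S_1),\Lambda(S_2)$, and $W'\subset A$ by $\Lambda(S_3),\Lambda(S_4),\Lambda(S_5)$.

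Let $B$ be obtained by attaching three legs to the hub, and let $W_B\subset B$ be generated by its three groups $\Lambda(S_j)$. Let $B'$ be a second copy of $B$.

In a leg, $\Lambda(S)\cap\Lambda(U)=1$ by Proposition~\ref{pr:malnormal}. By the normal form for amalgams, each of $W,W',W_B$ is therefore the free product of its three copies of $D$. Define
\[
\Gamma=B*_{W}A*_{W'}B',
\]
where the planes $S_0,S_1,S_2$ of $B$ are matched in order with the planes $S_0,S_1,S_2$ of $A$, and those of $B'$ with $S_3,S_4,S_5$, always respecting ordered bases. The group $\Gamma$ is torsion-free and contains $C=D*\ip a$.

\subsection{Linearity}

\begin{prop}\label{pr:linear}
If $\epsilon$ is small enough, $\Gamma$ embeds in $\Sp(16)$.
\end{prop}

\begin{proof}
The stars defining $A$ and $B$ have underlying spaces $V_A$ and $V_B$, of dimensions $10$ and $8$, and spaces of forms $\QQ_A$ and $\QQ_B$. Let $\Sigma,\Sigma'\subset V_A$ and $\Sigma_B\subset V_B$ be the sums of the three relevant planes $S_i$. Each has dimension $5$, and they contain the clean planes $P$, $P'$ and $P$ respectively. The matching of the $S_i$ extends to linear isomorphisms $\Sigma\cong\Sigma_B\cong\Sigma'$ which are isometries on the clean planes. This is because the triples $(u_0,u_1,u_2)$, $(e_0,e_1,e_2)$ and $(v_3,v_4,v_5)$ have the same Gram matrix. We must choose generic positive definite forms for which these isomorphisms are isometries.

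Let $\mathcal S$ be the affine space of symmetric bilinear forms on $\Sigma_B$ extending the given forms on $P$ and on each $S_j$. Restriction gives affine maps $\QQ_B\to\mathcal S$ and $\QQ_A\to\mathcal S\times\mathcal S$. Let $t_i$ be the vector $s-\beta u$ in the $i$th leg. Giving a form on a star amounts to giving the numbers $\ip{t_i,t_j}$ for $i\neq j$, and functionals $\ip{t_i,\cdot}$ on the central space which take the values $0$ and $\epsilon$ on the ordered basis of $U_i$. The relevant clean plane meets $U_i$ only in the line of its first basis vector. So both restriction maps are surjective.

For the same reason, there is a functional $\phi_i$ on the central space which vanishes on that clean plane and equals $1$ on the second basis vector of $U_i$. Define $q_A^0$ and $q_B^0$ by $\ip{t_i,\cdot}=\epsilon\phi_i$ and $\ip{t_i,t_j}=0$ for $i\neq j$. We have $\ip{t_i,t_i}=1-\beta^2$, so these forms are positive definite when $\epsilon$ is below a bound which does not depend on $N$. Their three restrictions to $\mathcal S$ are equal.

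The positive definite forms in $\QQ_B$ map onto an open neighborhood of this common restriction. By Fubini's theorem, almost every point of the neighborhood lifts to a generic positive definite form. So we can choose a generic positive definite $q_A$ near $q_A^0$ whose two restrictions lift to generic positive definite forms $q_B$ and $q_{B'}$.

By Proposition~\ref{pr:faithful}, these forms embed $A$ in $\Sp(10)$, and $B$ and $B'$ in $\Sp(8)$. Form a new star with central space $(V_A,q_A)$, attaching $(V_B,q_B)$ along $\Sigma$ and $(V_B,q_{B'})$ along $\Sigma'$. By Propositions~\ref{pr:hub}, \ref{pr:core} and~\ref{pr:support}, the groups $A,B,B'$ satisfy \eqref{eq:exact}, with common subgroups $W$ and $W'$. The new star has dimension $10+3+3=16$, and Proposition~\ref{pr:faithful} embeds $\Gamma$ in $\Sp(16)$.
\end{proof}

\subsection{Hyperbolicity}
We use the combination theorem of Bestvina and Feighn in the following form \cite{BF,KM,IKap}. Suppose $H_1$ and $H_2$ are hyperbolic, and $H_0$ is a common subgroup which is quasiconvex in both and malnormal in $H_2$. Then $H_1*_{H_0}H_2$ is hyperbolic, and $H_1$ and $H_2$ are quasiconvex in it.

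\begin{prop}\label{pr:hyperbolic}
The group $\Gamma$ is hyperbolic.
\end{prop}

\begin{proof}
The groups $C$ and $\Lambda(X)$ are hyperbolic, and their subgroups $D_i$ are quasiconvex. The subgroup $\Lambda(U)$ is quasiconvex and malnormal in $\Lambda(Y)$. Attaching legs one at a time, we see that $A$ and $B$ are hyperbolic, with quasiconvex vertex groups. Two more applications of the combination theorem will finish the proof, once we know that $W$, $W'$ and $W_B$ are quasiconvex and that $W_B$ is malnormal in $B$.

We treat quasiconvexity for $W_B$; the same argument works in $A$. Let $\TT$ be the Bass--Serre tree of $B$, whose edges are the cosets $bD_i$. Generate $B$ by a finite set of elements of its vertex groups. The quasiconvex subgroups $D_i$ and $\Lambda(S_i)$ intersect trivially, so their limit sets are disjoint, and Gromov products between their elements are bounded. Hence there is a constant $c$ with $|d\delta d'|\geq|\delta|-c$ for all $d,d'\in D_i$ and $\delta\in\Lambda(S_i)$. If $\delta\neq1$, then also $|d\delta d'|\geq1$, so the cosets $D_i$ and $\delta D_i$ are at distance at least $|\delta|/(c+1)$.

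Let $w=\delta_1\cdots\delta_m$, with $1\neq\delta_t\in\Lambda(S_{i_t})$ and $i_t\neq i_{t+1}$. The geodesic in $\TT$ from the base hub vertex to its translate by $w$ crosses the edges $\delta_1\cdots\delta_{t-1}D_{i_t}$ and $\delta_1\cdots\delta_tD_{i_t}$, for $t=1,\dots,m$. Every path from $1$ to $w$ in the Cayley graph must visit these cosets in order. So $|w|\geq\sum_t|\delta_t|/(c+1)$. Thus $W_B$ is undistorted, and hence quasiconvex.

For malnormality, let $\TT_0$ be the subtree formed by the edges $wD_i$ with $w\in W_B$. By the normal form, $W_B\cap\Lambda(X)=1$ and $W_B\cap\Lambda(Y_i)=\Lambda(S_i)$. In particular, each hub vertex of $\TT_0$ lies on exactly three edges of $\TT_0$, of the form $wD_0,wD_1,wD_2$. Suppose $1\neq x\in W_B\cap bW_Bb^{-1}$ with $b\in B$. Then $x$ preserves $\TT_0$ and $b\TT_0$.

If $x$ has an axis, the axis lies in both subtrees and passes through a hub vertex. This gives $w,w'\in W_B$ and $i\neq j$ with $wD_i=bw'D_i$ and $wD_j=bw'D_j$. So $w^{-1}bw'\in D_i\cap D_j=1$, and $b\in W_B$.

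Otherwise $x$ fixes a vertex in each subtree. So it lies in $w\Lambda(S_i)w^{-1}$ and in $bw'\Lambda(S_j)(bw')^{-1}$, for some $i,j$ and $w,w'\in W_B$. By Proposition~\ref{pr:malnormal}, a nontrivial element of $\Lambda(S_i)$ fixes no edge of $\TT$, so it fixes just one vertex. Hence $i=j$ and $w^{-1}bw'\in\Lambda(Y_i)$. By the same proposition $w^{-1}bw'\in\Lambda(S_i)$, and again $b\in W_B$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{s:proof}

By Propositions~\ref{pr:linear} and~\ref{pr:hyperbolic}, only the assertion about arbitrary representations remains. We use the superrigidity theorems of Corlette \cite{Cor} and Gromov--Schoen \cite{GS}, in their standard combined form for arithmetic groups (compare \cite{Mar,BL}).

\begin{thm}\label{th:superrigid}
Let $\mathbf G$ be a simply connected $\Q$-simple group such that $\mathbf G(\R)$ is the product of $\Sp(n,1)$, $n\geq2$, and a compact group. Every finite-dimensional complex representation of an arithmetic subgroup of $\mathbf G(\Q)$ agrees, on a subgroup of finite index, with an algebraic representation of $\mathbf G$.
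\end{thm}

We also need an elementary fact about generation.

\begin{lem}\label{le:generate}
Let $E$ be a nondegenerate real plane, spanned by vectors $u,v$ with $\ip{u,u}=\ip{v,v}=1$ and $\ip{u,v}\neq0$. Then $\Sp(\R u)$ and $\Sp(\R v)$ generate $\Sp(E)$ as an abstract group.
\end{lem}

\begin{proof}
All three groups are connected, so it suffices to check this on Lie algebras. The Lie algebra of $\Sp(E)$ is spanned by the symmetric tensors in $E\otimes E$ times imaginary quaternions, together with $u\otimes v-v\otimes u$. For imaginary $p,q$ we have
\[
[u\otimes u\otimes p,\ v\otimes v\otimes q]=\ip{u,v}\,(u\otimes v\otimes pq-v\otimes u\otimes qp).
\]
Taking $p=q$, and then $p\perp q$, gives everything not already in the two subalgebras.
\end{proof}

Let $\rho:\Gamma\to\GL_d(\C)$ be a homomorphism. If $V$ is any of the twelve legs or two hubs in $\Gamma$, Theorem~\ref{th:superrigid} gives an algebraic representation $\rho_V$ of $G_V$ which agrees with $\rho$ on a finite-index subgroup of $\Lambda(V)$. Let $E$ be a marked plane. By the Borel density theorem for arithmetic groups, every finite-index subgroup of $\Lambda(E)$ is Zariski dense in $G_E$. So $\rho_E:=\rho_V|_{G_E}$ is the only algebraic representation which agrees with $\rho$ on such a subgroup. In particular it does not depend on which $V$ containing $E$ we use.

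For a unit vector $u$ defined over $F$, write $G_u=G_{Fu}\cong\Sp(1)\times\Sp(1)$. With $U_n,u_n,v_n$ as in section~\ref{s:core}, and $0\leq n\leq5$, put
\[
M_n=\rho_{U_n}(G_{u_n}),\qquad M_n'=\rho_{U_n}(G_{v_n}).
\]
Since $D_n=a^nD_0a^{-n}$, uniqueness shows that conjugation by $\rho(a)^n$ takes $M_0$ to $M_n$ and $M_0'$ to $M_n'$.

For $n=0,1,2$, the plane $U_n$ is joined to the $n$th marked plane of the hub $X$ of $B$ by two legs, which share the plane $S_n$. The identifications along this chain all preserve the first basis vector, so they carry $u_n$ to $e_n$. Hence $M_n=\rho_X(G_{e_n})$. Let
\[
K=\rho_X(G_P).
\]
This group is compact, since $G_P=\Sp(2)\times\Sp(2)$. By Lemma~\ref{le:generate}, applied in both factors, $K$ is generated by $M_0$ and $M_1$. It is also generated by $M_1$ and $M_2$. So $\rho(a)$ normalizes $K$.

In the same way, the hub of $B'$ gives a compact group $K'$ which is generated by $M_3'$ and $M_4'$, and also by $M_4'$ and $M_5'$. So $\rho(a)$ normalizes $K'$, and therefore $K'$ contains $M_0'$.

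Let $D'$ be a finite-index subgroup of $D=D_0$ on which $\rho$ agrees with $\rho_{U_0}$, and let $x\in D'$. By Lemma~\ref{le:generate}, $G_{U_0}$ is generated by $G_{u_0}$ and $G_{v_0}$. Hence $\rho(x)\in(KK')^r$ for some $r$. This set is compact, and it is invariant under conjugation by $\rho(a)$. So it contains $\rho(a^nxa^{-n})$ for every $n\in\Z$.

Finally, if $x\neq1$, the elements $a^nxa^{-n}$ of $D*\ip a$ are distinct. So $\rho$ cannot be both faithful and discrete. \qed

\end{document}
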